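# CIRCLE ACTIONS WITH FEW FIXED COMPONENTS AND PETRIE'S CONJECTURE

Claude

*Autonomous unpublished manuscript*

**Abstract.** Petrie's conjecture predicts that a homotopy $\mathbf{CP}^n$ with a non-trivial smooth circle action has the Pontryagin class of $\mathbf{CP}^n$. It has been known since 1981 for actions with at most four fixed components. We prove it for any given number of fixed components, in all sufficiently large dimensions. We also prove it when every fixed component has Euler number at least $(n+1)^{1-\delta}$, for an absolute constant $\delta>0$. No condition is imposed on the weights or the isotropy groups.

## Introduction

All manifolds and actions are smooth. A **cohomology $\mathbf{CP}^n$** is a closed $2n$-manifold $M$ with $H^*(M,\mathbf Z)=\mathbf Z[x]/(x^{n+1})$ and $\deg x=2$. Its Pontryagin class is **standard** if $p(M)=(1+x^2)^{n+1}$. A **fixed component** of a circle action is a connected component of its fixed point set.

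For each $n\ge3$, infinitely many Pontryagin classes occur among the manifolds homotopy equivalent to $\mathbf{CP}^n$. Petrie [Pe1] conjectured that only the standard one is compatible with a non-trivial circle action. The conjecture holds for $n\le4$ by Dejter [Dj] and James [Ja]. Its conclusion is also known for actions of tori of large rank [Pe2], [DW], for actions preserving a stable almost complex structure with $c_1=(n+1)x$ [Ha], and for certain $\mathrm{Pin}(2)$-actions with $n<12$ [De].

For a circle action with no extra structure, the classical approach is through the number $k$ of fixed components. Wang [Wa] and Yoshida [Yo] settled $k=2$, Tsukada and Washiyama [TW] settled $k=3$, and Masuda [Ma] settled $k=4$. One difficulty is that the normal weights need not be those of a linear action, as Petrie's exotic actions show [Pe1]. Our first result treats every $k$, once the dimension is large.

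**Theorem A.** *For every $k$ there is an $n_0(k)$ with the following property. If a cohomology $\mathbf{CP}^n$ with $n\ge n_0(k)$ admits a non-trivial circle action with at most $k$ fixed components, then its Pontryagin class is standard. One can take $\log\log n_0(k)=O(k)$.*

Many more components are allowed if none of them is very small.

**Theorem B.** *There is an absolute constant $\delta>0$ with the following property. If a cohomology $\mathbf{CP}^n$ admits a non-trivial circle action with $\chi(F)\ge(n+1)^{1-\delta}$ for every fixed component $F$, then its Pontryagin class is standard.*

Here $\chi(F)=\frac12\dim F+1$, and these numbers add up to $n+1$. Both theorems follow from the next one, which only asks that the small components carry a small share of this sum.

**Theorem C.** *There is an absolute constant $C$ with the following property. Let the circle act non-trivially on a cohomology $\mathbf{CP}^n$. Suppose that for some integer $K\ge2$ the fixed components $F$ satisfy*
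$$1+\sum_{\chi(F)<(n+1)/K}\chi(F)\ \le\ \frac{n+1}{K^C}.$$
*Then the Pontryagin class is standard.*

**Remark D.** (1) We do not prove the full conjecture. Theorem C does not apply when all fixed points are isolated, and Theorem A says nothing about $k=5$ in low dimensions. The constants have not been optimized.

(2) The theorems show that a counterexample of dimension $2n$ has at least $c\log\log n$ fixed components, for an absolute constant $c>0$. One of them has Euler number less than $(n+1)^{1-\delta}$.

The proof regards the equivariant Chern roots along a fixed component as a finite set of points in a plane. Localization on the fixed sets of finite subgroups compares the moments of these sets. Together with an argument of Cayley–Bacharach type (cf. [EGH]) and Wu's formula modulo a large prime, this determines the Chern characters of the weight bundles along the large components, apart from their rank and first Chern class. All but a few top Pontryagin classes of $M$ follow. The remaining ones are fixed by a vanishing theorem for $\mathrm{Spin}^c$ indices. This last step is the method of Atiyah–Hirzebruch [AH], as applied to the conjecture by Petrie [Pe1] and Hattori [Ha].

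**Notation.**

**1.** We put $N=n+1$. Dimensions, ranks and cohomological degrees are counted over $\mathbf C$ from now on. Thus $\dim M=n$ and $x$ has degree 1.

**2.** $\mathbf A$ is the plane of complex polynomials $\ell(x)$ of degree $\le1$. The **slope** $\kappa=\kappa(\ell)$ is the coefficient of $x$.

**3.** A **measure** is a finitely supported function on $\mathbf A$. A multiset is regarded as a measure with non-negative integer values. We write $\mu(g)=\sum_\ell\mu(\ell)g(\ell)$.

**4.** For a complex vector bundle $V$, $s_r(V)$ is the $r$-th power sum of its Chern roots.

## §1. Preliminaries and the linear example

**(1.0).** Let $S^1$ act non-trivially on a cohomology $\mathbf{CP}^n$, denoted $M$, with fixed components $F_i$. We use the following standard facts; see [Br, Ch. VII], [Pe1] and [HY].

**Fact 1.0A.** $H^*(F_i,\mathbf Z)=\mathbf Z[y]/(y^{m_i})$, where $y=x|F_i$, and $\sum m_i=N$.

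**1.0B.** The action lifts to the line bundle $L$ with $c_1(L)=x$. The weights $a_i\in\mathbf Z$ of $L$ along the $F_i$ are distinct.

**1.0C.** Write $x$ also for the equivariant first Chern class of $L$, and $u$ for the generator of $H^*(BS^1)$. Then $H^*_{S^1}(M,\mathbf Q)$ is generated by $x$ and $u$, and $x|F_i=y+a_iu$.

We consider only homogeneous equivariant classes, and set $u=1$. So a class of degree $r$ restricts on $F_i$ to a polynomial in $x$ of degree $\le r$, taken modulo $y^{m_i}=(x-a_i)^{m_i}$. Conversely, a polynomial of degree $\le r$ defines a class of degree $r$. We put $m(b)=m_i$ if $b=a_i$, and $m(b)=0$ for all other $b$.

Decompose $(TM\otimes\mathbf C)|F_i=\bigoplus_{w\in\mathbf Z}T_{i,w}$ according to the weights. Write the total Chern class of $T_{i,w}$ as a polynomial in $y$ of degree $<m_i$, and factor it as $\prod(1+\kappa y)$ with $\operatorname{rank}T_{i,w}$ factors. The numbers $\kappa$ are algebraic integers, possibly zero. Each gives a point
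$$\ell(x)=w+\kappa(x-a_i)\in\mathbf A,$$
which we call a **root of $F_i$ of weight $w$**. The multiset $X_i$ of all $2n$ roots is invariant under $\ell\mapsto-\ell$.

Let $s_r(i,w)$ be the sum of $\kappa^r$ over the roots of weight $w$. It is an integer, and $s_r(T_{i,w})=s_r(i,w)y^r$.

For $d\ge1$, let $Z=Z(i,d)$ be the component of $M^{\mathbf Z/d}$ containing $F_i$. The normal bundle of $F_i$ in $Z$ has equivariant Euler class
$$P_{i,d}(x)=\prod\ell(x),$$
where $\ell$ runs over the roots whose weight is a positive multiple of $d$. Let $\nu(i,d)$ be the number of factors, so that $\dim Z=m_i-1+\nu(i,d)$.

Over $Z$, the bundle $TM\otimes\mathbf C$ splits into equivariant eigenbundles $T_\rho$, $\rho\in\mathbf Z/d$. The class $s_r(T_\rho)$ restricts on $F_i$ to the polynomial
$$\varphi_i^{\rho,r}(x)=\sum_{\ell\in X_i,\ \ell(a_i)\equiv\rho\ (d)}\ell(x)^r.$$

The orientability below is essentially due to Edmonds [Ed]; see also [BT].

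**Lemma 1.1.** *Let $Z=Z(i,d)$. If $F_j\subset Z$, then $d\mid a_j-a_i$. The manifold $Z$ is orientable, and every equivariant class $c$ on $Z$ of degree $<\dim Z$ satisfies*
$$\sum_{F_j\subset Z}\pm\int_{F_j}\frac{c}{P_{j,d}}=0,$$
*with signs independent of $c$.*

*Proof.* The group $\mathbf Z/d$ acts on $L|Z$ by a single character, which gives the first assertion.

A finite cover of the circle acts on a $\mathrm{Spin}^c$ structure of $M$. Let $g$ generate $\mathbf Z/d$. A lift of $g$ acts on the determinant line over $Z$ by a constant. After fixing a square root of this constant, we obtain a continuous lift of $dg$ to $\mathrm{Spin}(T_zM)$, $z\in Z$. The part of $dg$ with rotation angles in $(0,\pi)$ has a canonical lift. Dividing by it leaves a volume element of the $(-1)$-eigenspace of $dg$. Hence the normal bundle of $Z$ is orientable, and so is $Z$.

The displayed identity is the localization formula [AB]. ∎

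**Lemma 1.2.** *Let $c$ be a class of degree $s$ on $Z(i,d)$ which vanishes on all fixed components other than $F_i$. Then*
$$c|F_i\equiv h\,P_{i,d}\pmod{y^{m_i}}$$
*for a polynomial $h$ of degree $\le s-\nu(i,d)$. In particular, $c|F_i=0$ if $s<\nu(i,d)$.*

*Proof.* Apply **(1.1)** to $c\,(x-a_i)^t$ for $0\le t<m_i-1+\nu(i,d)-s$. It shows that the coefficient of $y^{m_i-1-t}$ in $c/P_{i,d}$ is zero. ∎

The product formula in (2) below is well known [Pe1].

**Lemma 1.3.** *(1) Every non-zero weight of $F_i$ divides $a_j-a_i$ for some $j\ne i$.*

*(2) The product of the positive weights of $F_i$ is $\prod_{j\ne i}|a_j-a_i|^{m_j}$.*

*(3) Let $q$ be 1 or a prime power. Then $P_{i,q}$ is congruent modulo $y^{m_i}$ to a constant times $\prod(x-a_j)^{m_j}$, taken over the $j\ne i$ with $q\mid a_j-a_i$. Consequently*
$$\sum_{w\ne0,\ q\mid w}\frac{s_r(i,w)}{w^r}=2\sum_{j\ne i,\ q\mid a_j-a_i}\frac{m_j}{(a_i-a_j)^r}\qquad(1\le r<m_i).$$

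*Proof.* Let $c_d=\prod(x-a_j)^{m_j}$, taken over the $j\ne i$ with $d\mid a_j-a_i$. By **(1.2)** we have $\nu(i,d)\le\deg c_d$. This gives (1).

The class $(x-a_i)^{m_i-1}c_1$ has integral $\pm1$ over $M$. Localizing this integral gives (2).

Comparing $p$-adic valuations in (2) gives $\sum_{s\ge1}\nu(i,p^s)=\sum_{s\ge1}\deg c_{p^s}$. So $\nu(i,q)=\deg c_q$ for every prime power $q$, and this also holds for $q=1$. Thus $h$ is constant when **(1.2)** is applied to $c_q$. Taking logarithms gives the last formula. ∎

**Lemma 1.4.** *(1) For each $r$ there is a polynomial $Q_r$ of degree $\le r$ with $Q_r\equiv\sum_{\ell\in X_i}\ell^r$ modulo $(x-a_i)^{m_i}$ for all $i$. Its term of degree $r$ is the non-equivariant class $s_r(TM\otimes\mathbf C)$.*

*(2) Let $i\ne j$, and use the coordinates $\alpha=\ell(a_i)$, $\beta=\ell(a_j)$ on $\mathbf A$. Then $X_i(\alpha^s\beta^t)=X_j(\alpha^s\beta^t)$ for $s<m_j$ and $t<m_i$.*

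*Proof.* For (1), apply **(1.0C)** to the equivariant class $s_r(TM\otimes\mathbf C)$. For (2), note that
$$(a_j-a_i)\,\ell=\alpha(a_j-x)+\beta(x-a_i),$$
and expand in the basis $(a_j-x)^s(x-a_i)^t$, $s+t=r$. By (1), the coefficients of $Q_r$ agree with those of $\sum_{X_i}\ell^r$ for $t<m_i$, and with those of $\sum_{X_j}\ell^r$ for $s<m_j$. ∎

**Lemma 1.5.** *Let $J$ be a set of indices with $i\notin J$. Let $g,h$ be non-zero polynomials with $\deg g+\deg h+|J|\le m_i-2$. Suppose that, for some constant $c$,*
$$g\equiv h\exp(cy)\prod_{j\in J}(x-a_j)^{m_j}\pmod{y^{m_i}}.$$
*Then $\deg g\ge\sum_{j\in J}m_j$.*

*Proof.* The polynomial
$$\Bigl(g'h-gh'-gh\Bigl(c+\sum_{j\in J}\frac{m_j}{x-a_j}\Bigr)\Bigr)\prod_{j\in J}(x-a_j)$$
has degree $\le m_i-2$ and is divisible by $y^{m_i-1}$. So it is zero. Comparing residues of logarithmic derivatives shows that $g$ vanishes to order $\ge m_j$ at $a_j$. ∎

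**Definition and Example 1.6.** Let $\Gamma$ be a measure supported on non-constant $\ell$ with $\ell(a_i)\in\mathbf Z$. We say that $\Gamma$ **represents $F_i$ up to degree $T$** if
$$s_r(i,w)=\sum_{\ell(a_i)=w}\Gamma(\ell)\,\kappa(\ell)^r\qquad\text{for all }w\text{ and }2\le r\le T.$$
If this holds with $T=m_i-1$, we say that $\Gamma$ **represents** $F_i$.

Let $\Gamma_0$ be the measure with mass $m_j$ at each of the two points $\pm(x-a_j)$, for all $j$. We call $F_i$ **standard** if $\Gamma_0$ represents it. For a linear action on $\mathbf{CP}^n$, the Euler sequence shows that every fixed component is standard. The values $r=0,1$ are left out of the definition, so the weights of a standard component need not be linear.

## §2. The determination of the roots of the large components

**(2.0).** Assume the hypothesis of Theorem C. Replacing $K$ by $K^7$ and $C$ by $C/7$, we may suppose that $K\ge100$.

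Call $F_i$ **large** if $m_i\ge N/K$, and **small** otherwise. There are at most $K$ large components. Put
$$S=1+\sum_{F_j\text{ small}}m_j,\qquad H=K^2,\qquad R=\lfloor N/K^{10}\rfloor,\qquad E=K^2R,\qquad R'=\lfloor N/K^3\rfloor.$$
The hypothesis says that $K^CS\le N$.

A number is **negligible** if it is at most $K^cS$, where $c$ is an absolute constant independent of $C$. For example, the number of fixed components is negligible. Only finitely many constants $c$ occur below, and we take $C$ so large that all the negligible numbers which occur are less than $R/100$. One further lower bound on $C$ is imposed in **(2.6)**.

Let $a_-\le a_+$ be the least and greatest $a_i$ among the large components. Call the corresponding components **extreme**, and put
$$D=a_+-a_-,\qquad a_*=(a_-+a_+)/2.$$

This section proves the following result. It is the combination of **(2.3)**, **(2.10)** and **(2.12)**.

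**Key Proposition 2.1.** *Every large component is standard.*

**Lemma 2.2.** *Let $F_i$ be large and $w>0$. Suppose that $Z(i,w)$ contains no other large component; this holds if $w>D$. Then every root of $F_i$ of weight $\pm w$ equals $\pm(x-a_j)$ for some small $F_j\subset Z(i,w)$.*

*Proof.* Apply **(1.2)** to $c=\prod(x-a_j)^{m_j}$, taken over the other fixed components of $Z(i,w)$. Its degree is less than $m_i$, so $c=hP_{i,w}$ as polynomials. Comparing degrees shows that all $\nu(i,w)$ factors of $P_{i,w}$ are non-constant.

So a root of weight $w$ is $\kappa(x-a_j)$ with $\kappa=w/(a_i-a_j)$. This rational number is an algebraic integer, and $w\mid a_i-a_j$. Hence $\kappa=\pm1$. ∎

We first dispose of the easy case of one component of very small codimension, for which we claim no novelty.

**Lemma 2.3.** *If there is only one large component, then it is standard.*

*Proof.* Call it $F_1$ and normalize $a_1=0$. By **(2.2)** and **(1.3)**(3), its roots of non-zero weight are the $\pm(x-a_j)$, $j\ne1$, with multiplicities $m_j$. It remains to show that $s_r(1,0)=2m_1$ for even $r$ with $2\le r<m_1$.

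Choose $l$ with $d=|a_l|$ maximal, and put $m'=m(-a_l)$. By **(2.2)**, $F_l\subset Z(1,d)$. Hence $\nu(l,d)=m_1+m'$. On $Z(1,d)$ consider the class
$$\bigl(s_r(T_0)-\varphi_1^{0,r}(x)\bigr)(x+a_l)^{m'}.$$
It vanishes on all fixed components other than $F_l$. Its degree is less than $\nu(l,d)$, so it also vanishes on $F_l$ by **(1.2)**.

The weights of $F_l$ are at most $2d$ by **(1.3)**(1). So the weights $d$ and $2d$ have multiplicities $m_1+\varepsilon$ and $m'-\varepsilon$, for some integer $\varepsilon$. Evaluating the restriction of our class to $F_l$ at $x=a_l$ gives
$$s_r(1,0)=2(m_1+\varepsilon)-2\varepsilon\,2^r.$$
Now compute $Q_r(a_l)$ at $F_l$ and at $F_1$. With $w$ running over the positive weights of $F_l$, counted with multiplicity, we get
$$\sum w^r=\sum_{j\ne l}m_j|a_l-a_j|^r+\varepsilon\bigl(d^r-(2d)^r\bigr).$$
Each side involves at most $S+2$ distinct positive numbers. By Vandermonde's determinant, each number has the same coefficient on both sides. Then **(1.3)**(2) gives $2^{-\varepsilon}=1$, so $\varepsilon=0$. ∎

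For the rest of this section we assume $D>0$.

Call two distinct large components $F_i,F_j$ **$d$-linked** if $Z(i,d)=Z(j,d)$ and $\varphi_i^{\rho,r}=\varphi_j^{\rho,r}$ for all $\rho\in\mathbf Z/d$ and $r\le R$. The second condition says that the roots of $F_i$ and of $F_j$ with weights in any given residue class have the same moments up to degree $R$.

Any two large components are 1-linked by **(1.4)**. Let $W$ be the largest $d$ for which a $d$-linked pair exists. Then $W\le D$.

**Lemma 2.4.** *If $F_i$ is large and $d>W$, then $\nu(i,d)\le E$.*

*Proof.* For each other large $F_j\subset Z(i,d)$, choose $\rho$ and $r\le R$ with $\varphi_i^{\rho,r}\ne\varphi_j^{\rho,r}$. The class $s_r(T_\rho)-\varphi_j^{\rho,r}(x)$ vanishes on $F_j$ and restricts to a non-zero polynomial on $F_i$.

Multiply these classes together, and by $(x-a_j)^{m_j}$ for all small $F_j$. The product has degree at most $KR+S\le E<m_i$, so it is non-zero on $F_i$. Now apply **(1.2)**. ∎

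We next show that only a few non-constant roots have weight above $W$. The first step controls the roots on a single line of $\mathbf A$.

**Lemma 2.5.** *Let $F_i$ be large.*

*(1) Let $b\ne a_i$ be an algebraic number whose conjugates all have the same real part. Then at most $H$ distinct roots of $F_i$ vanish at $b$.*

*(2) For $H\le r\le R'$ we have $s_r(i,0)=\sum_\xi c_\xi(r)\xi^r$. Here the $\xi$ are distinct non-zero numbers, and the $c_\xi$ are non-zero polynomials with $\sum(\deg c_\xi+1)\le H$.*

*Proof.* In case (2) put $b=a_i$. Let $\Lambda\subset\mathbf A$ be the line $\ell(b)=0$. Choose an extreme component $F_e$ with $|a_e-\operatorname{Re}b|\ge D/2$.

A root of $F_e$ of weight $w$ on $\Lambda$ has slope $w/(a_e-b)$. The integers $w$ for which this is an algebraic integer form an ideal. A non-zero algebraic integer has a conjugate of absolute value $\ge1$, so the non-zero elements of this ideal satisfy $|w|\ge D/2$. Thus at most five of its elements have $|w|\le D$. Roots with $|w|>D$ have slope $\pm1$ by **(2.2)**. Hence $X_e$ has at most seven distinct points on $\Lambda$.

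Put $\mu=X_i-X_e$. By **(1.4)**, $\mu$ annihilates all polynomials on $\mathbf A$ of degree $<N/K$. Let $Y$ be the part of its support outside $\Lambda$, so that $|Y|\le4N$. Let $I_t$ be the space of polynomials of degree $\le t$ vanishing on $Y$, and let $h(t)\le|Y|$ be its codimension. The function $h$ is non-decreasing, so there is a $t$ with
$$N/(4K)\le t<N/(2K),\qquad h(t)-h(t-1)\le20K.$$

The kernel of the restriction of $I_t$ to $\Lambda$ is the equation of $\Lambda$ times $I_{t-1}$. So the image has codimension $h(t)-h(t-1)$ in the space $V$ of polynomials of degree $\le t$ on $\Lambda$. This image lies in the kernel of the bilinear form $(f,g)\mapsto(\mu|\Lambda)(fg)$ on $V$. Therefore the form $(X_i|\Lambda)(fg)$ on $V$ has rank at most $20K+7\le H$.

In case (1), use the weight $\ell(a_i)$ as a coordinate on $\Lambda$. Then $X_i|\Lambda$ is a positive measure on the real axis. The rank of the form is the smaller of $t+1$ and the size of the support, and (1) follows.

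In case (2), use the slope as a coordinate. The matrix of the form is the Hankel matrix of the numbers $s_r(i,0)$. Its first $H+1$ rows are dependent, which gives a linear recurrence of order $\le H$. Since $R'\le t$, (2) follows. ∎

**Lemma 2.6.** *Let $F_i$ be large and let $v$ be an algebraic unit. Suppose that*
$$(v^r-1)\,s_r(i,0)=\sum\pm\lambda^r\qquad(1\le r\le R'),$$
*where the right side has at most $8E$ terms, with fixed signs and fixed algebraic integers $\lambda$. Then $v$ is a root of unity of order $\le H$.*

*Proof.* Write $\sigma_r=s_r(i,0)$ and $m=m_i$. Substitute the expression of **(2.5)**(2), putting $c_\xi=0$ for the $\xi$ which do not occur there. Since $R'-H>2H+8E$, we obtain an identity of exponential polynomials. So each $c_{\xi/v}-c_\xi$ is an integer $n_\xi$. We have $\sum|n_\xi|\le8E$, and $n_\xi\ne0$ only if $\xi$ is an algebraic integer.

Suppose the conclusion is false. If $c_\xi\ne0$, the numbers $\xi,\xi v,\dots,\xi v^H$ are distinct, so $c_{\xi v^t}=0$ for some $t\le H$. Hence $c_\xi=n_{\xi v}+\dots+n_{\xi v^t}$. Thus $c_\xi$ is an integer with $|c_\xi|\le8E$, and $\xi$ is an algebraic integer because $v$ is a unit. We have obtained
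$$(*)\qquad\sigma_r=\sum c_\xi\xi^r\quad(H\le r\le R'),\qquad\sum|c_\xi|\le8EH<R'/9.$$

Put $t_0=\lceil4m/R'\rceil$. The interval
$$\Bigl(\frac{2m}{t_0+2/3},\ \frac{2m}{t_0+1/3}\Bigr)$$
lies in $(R'/3,R'/2)$ and has length at least $N/K^8\ge N^{1-8/C}$. By Hoheisel's theorem [Ho], there is a $\theta<1$ such that $[z,z+z^\theta]$ contains a prime for all large $z$. Since $N\ge100^C$, our interval contains a prime $p$ once $C$ is large enough. The residue of $2m$ modulo $p$ then lies in $(p/3,2p/3)$.

Apply the Steenrod operation $\mathcal P^1$ modulo $p$ to $s_r(T_{i,0})=\sigma_ry^r$. This gives
$$\sigma_{r+p-1}\equiv\sigma_r\pmod p\qquad(0<r<p).$$
By Wu's formula (cf. [MS, §19]), the operation $\mathcal P^1$ into the top cohomology of $F_i$ is multiplication by $\frac12s_{p-1}(T_{i,0})$. Since $\mathcal P^1y^{m-p}=(m-p)y^{m-1}$, we get
$$\sigma_{p-1}\equiv2m\pmod p.$$

Reduce $(*)$ modulo a prime ideal above $p$. Discard the $\xi$ with zero residue, and collect those with the same residue $\bar\xi$ into one term with integer coefficient $c_{\bar\xi}$. The first congruence gives
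$$\sum c_{\bar\xi}\,(\bar\xi^{\,p-1}-1)\,\bar\xi^{\,r}=0\qquad(H\le r<p).$$
By Vandermonde's determinant, every $c_{\bar\xi}(\bar\xi^{\,p-1}-1)$ is zero in the residue field. So $2m\equiv\sigma_{p-1}\equiv\sum c_{\bar\xi}\pmod p$. But $|\sum c_{\bar\xi}|<R'/9<p/3$, a contradiction. ∎

**Lemma 2.7.** *If $F_i$ is large, then the number of its distinct non-constant roots of weight $w$ with $|w|>W$ is negligible, all such $w$ being taken together.*

*Proof.* Let $B$ consist of the $a_j$ with $F_j$ small, together with the numbers
$$\frac{a_j-\zeta a_{j'}}{1-\zeta},$$
where $F_j,F_{j'}$ are distinct large components and $\zeta\ne1$ is a root of unity of order $\le2H$. The size of $B$ is negligible. All conjugates of the displayed number have real part $(a_j+a_{j'})/2$. By **(2.5)**(1), it suffices to prove that every non-constant root of weight $w>W$ of a large component has its zero in $B$.

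Suppose not. Choose a counterexample with $w$ maximal. Say it is a root of $F_i$ with zero $b\notin B$, and put $Z=Z(i,w)$. By **(2.4)**, $\nu(j,w)\le E$ for every large $F_j\subset Z$.

We claim that some large $F_j\subset Z$ with $j\ne i$ satisfies
$$(**)\qquad P_{j,w}(b)=0\quad\text{and}\quad\varphi_j^{0,r}(b)=\varphi_i^{0,r}(b)\ \text{ for all }r\le R'.$$
Assume otherwise. For each large $F_j\subset Z$ with $j\ne i$, take the class $P_{j,w}(x)$ if $P_{j,w}(b)\ne0$. If $P_{j,w}(b)=0$, take $s_r(T_0)-\varphi_j^{0,r}(x)$, for an $r$ at which the second condition fails. Let $c$ be the product of these classes, of $(x-a_j)^{m_j}$ for all small $F_j$, and of $P_{i,w}(x)/(x-b)$.

The degree of $c$ is at most $KR'+S+E<N/K-1$, so **(1.1)** applies. For $j\ne i$, the quotient $c/P_{j,w}$ on $F_j$ is zero or a polynomial of degree $<m_j-1$. So it contributes nothing. On $F_i$ the quotient is $g(x)/(x-b)$, with $\deg g<m_i-1$ and $g(b)\ne0$. Its integral is $\pm g(b)(b-a_i)^{-m_i}\ne0$. This contradiction proves the claim.

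Take $j$ as in $(**)$. By the maximality of $w$, the factor of $P_{j,w}$ vanishing at $b$ has weight exactly $w$. So $w/(a_i-b)$ and $w/(a_j-b)$ are both algebraic integers. Since $w\mid a_j-a_i$, the same is true of
$$\eta=\frac{a_j-b}{a_i-b}=1+\frac{a_j-a_i}{a_i-b}\qquad\text{and}\qquad\eta^{-1}=1+\frac{a_i-a_j}{a_j-b}.$$
Thus $\eta\ne1$ is a unit.

Divide the second equation of $(**)$ by $(b-a_j)^r$, and separate the roots of weight zero. This gives
$$\eta^{-r}s_r(i,0)-s_r(j,0)=\sum\pm\lambda^r\qquad(1\le r\le R').$$
Here $\lambda=\ell(b)/(b-a_j)$, and $\ell$ runs over the at most $4E$ roots of $F_i$ and $F_j$ whose weights are non-zero multiples of $w$. By the previous paragraph these $\lambda$ are algebraic integers.

Apply any $\tau\in\mathrm{Gal}(\overline{\mathbf Q}/\mathbf Q)$, subtract the original equation, and multiply by $\eta^r$. We obtain the hypothesis of **(2.6)** with $v=\eta/\tau(\eta)$. So all conjugates of the unit $\eta$ have the same absolute value, which must be 1. Taking $\tau$ to be complex conjugation shows that $\eta^2$ has order $\le H$. Hence $b=(a_j-\eta a_i)/(1-\eta)\in B$, a contradiction. ∎

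Call a weight of $F_i$ **active** if it has a non-constant root. Call it **thin** if it has at most $R/4$ distinct roots, and **thick** otherwise. There are at most $8N/R$ thick weights, which is a negligible number.

**Lemma 2.8.** *Let $F_i,F_j$ be $d$-linked.*

*(1) Suppose that each residue class modulo $d$ contains a negligible number of active weights of $F_i$ and of $F_j$. Then some measure $\Gamma$ represents both components up to degree $R/3$. For $\ell$ in its support, $\ell(a_i)$ and $\ell(a_j)$ are active weights of $F_i$ and $F_j$ respectively, and are congruent modulo $d$.*

*(2) If the total numbers of active weights are negligible, then some measure represents both $F_i$ and $F_j$. It has a negligible number of points on each line $\ell(a_i)=w$.*

*(3) At most one measure represents $F_i$ up to degree $R/3$ and has a negligible number of points on each line $\ell(a_i)=w$. If $w$ is thin, this measure agrees with $X_i$ at the non-constant points of that line.*

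*Proof.* (1) Use the coordinates $\alpha,\beta$ of **(1.4)**, so that $\kappa=(\beta-\alpha)/(a_j-a_i)$. Fix a residue class, and let $\Omega,\Omega'$ be the sets of active weights of $F_i,F_j$ in it.

Let $\mu,\mu'$ be the parts of $\kappa X_i,\kappa X_j$ with weights in this class. They are supported on $\{\alpha\in\Omega\}$ and $\{\beta\in\Omega'\}$ respectively, and have the same moments up to degree $R-1$. Let $f_w(\alpha)$ and $g_{w'}(\beta)$ be the Lagrange bases for $\Omega$ and $\Omega'$. Put
$$\gamma(w,w')=\mu(f_wg_{w'})=\mu'(f_wg_{w'}).$$
For $w\in\Omega$ and a polynomial $g(\beta)$ of degree $\le R/3$, we have
$$\sum_{\ell\in X_i,\ \alpha=w}\kappa\,g(\beta)=\mu(f_wg)=\mu'(f_wg)=\sum_{w'\in\Omega'}\gamma(w,w')g(w').$$
Take $g=\bigl((\beta-w)/(a_j-a_i)\bigr)^{r-1}$. For $r\ge2$ the term $w'=w$ disappears.

Give the point $(\alpha,\beta)=(w,w')$ the mass $\gamma(w,w')/\kappa$ whenever $w\ne w'$, and do this in every residue class. The resulting measure represents $F_i$ up to degree $R/3$. By symmetry it does the same for $F_j$.

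(2) Repeat the construction with $d=1$. By **(1.4)**(2), the degree of $g$ may now be as large as $m_i-2$, and as large as $m_j-2$ in the symmetric step.

(3) This is Vandermonde's determinant in the non-zero slopes. ∎

**Lemma 2.9.** *Let $F_i,F_j$ be $W$-linked. Then they have a negligible number of active weights. They are both represented by a measure $\Gamma$ with support of negligible size and with the following properties, where $\alpha=\ell(a_i)$ and $\beta=\ell(a_j)$.*

*(1) $\Gamma(-\ell)=\Gamma(\ell)$, and $\alpha\equiv\beta\pmod W$ on the support.*

*(2) At non-constant points, $\Gamma$ agrees with $X_i$ where $|\alpha|>W$, and with $X_j$ where $|\beta|>W$.*

*(3) Let $q$ be 1 or a prime power, and let $b\ne a_i$. The total mass of the points with $\ell(b)=0$ and $q\mid\alpha$ is $2m(b)$ if $b-a_i\in q\mathbf Z$, and is zero otherwise. The same holds with $i$ and $j$ exchanged.*

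*Proof.* A residue class modulo $W$ has at most three elements in $[-W,W]$. So, by **(2.7)**, we can apply **(2.8)**(1) to obtain $\Gamma$. Weights outside $[-W,W]$ are thin by **(2.7)**. Properties (1) and (2) now follow from **(2.8)**.

Call a point of the support *exceptional* if $|\alpha|>W$, or $|\beta|>W$, or $\alpha=0$, or $\alpha$ is a thick weight of $F_i$. By (1), (2) and **(2.7)**, there is a negligible number of exceptional points. Every other point has positive mass by **(2.8)**(3), and has $\beta-\alpha\in\{\pm W,\pm2W\}$.

For a point of the support with $\alpha\ne0$, put $z=\kappa/\alpha$. This is the rational number $1/(a_i-b)$, where $b$ is the zero of $\ell$. By **(1.3)**(3),
$$(***)\qquad\sum_{\alpha\ne0,\ q\mid\alpha}\Gamma(\ell)z^r=2\sum_{l\ne i,\ q\mid a_l-a_i}\frac{m_l}{(a_i-a_l)^r}\qquad(2\le r\le R/3).$$
Choose a non-zero real polynomial $f$ of negligible degree which vanishes at all $1/(a_i-a_l)$ and at the values of $z$ at the exceptional points. Taking $q=1$, we find that $\sum\Gamma(\ell)z^2f(z)^2=0$, where the sum is over the other points. Their masses are positive, so their values of $z$ are zeros of $f$. Each value belongs to at most four of them. Thus the support has negligible size.

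Property (3) now follows from $(***)$ by Vandermonde's determinant. An active weight is either thick or carries a point of the support, so the number of active weights is negligible. Finally, **(2.8)**(2) and (3) show that $\Gamma$ represents both components. ∎

**Lemma 2.10.** *In the situation of **(2.9)**, $F_i$ and $F_j$ are the two extreme components, and $\Gamma=\Gamma_0$.*

*Proof.* Write $|a_j-a_i|=tW$, with $t$ a positive integer. We first show that $t=1$.

The points of the support with zero $a_j$ have $\alpha\in W\mathbf Z$ and total mass $2m_j$. Those with $|\alpha|>W$ are roots of $F_i$. Their slopes are rational, hence integers, and their total mass is at most $HE<m_j$ by **(2.4)** and **(2.5)**(1). So the two points with $\alpha=\pm W$ have as total mass an integer $\mu$ with $0<\mu\le2N$. Their slopes are $\pm1/t$.

Since $s_r(j,0)$ is an integer, $t^r$ divides $\mu$ for all even $r<m_j$. As $2^{N/K-2}>2N$, this forces $t=1$. Hence all slopes in the support are integers.

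Suppose that some large $F_l$ has $a_l$ outside the segment joining $a_i$ and $a_j$. Say $a_j$ lies between $a_i$ and $a_l$. Every point of the support with zero $a_l$ then has $|\alpha|\ge|a_l-a_i|>W$. As above, these points have total mass at most $HE<2m_l$, contrary to **(2.9)**(3). So $F_i,F_j$ are extreme and $W=D$.

Points of the support with $|\alpha|>D$ or $|\beta|>D$ have slope $\pm1$ by **(2.2)**. Among the others, only $\pm2(x-a_*)$ can have a different slope. Apply **(2.9)**(3) with $b=a_*$ and with $q$ the largest power of 2 dividing $D$. Since $D/2\notin q\mathbf Z$, it says that these two points have mass zero.

So all slopes are $\pm1$, and **(2.9)**(3) with $q=1$ gives $\Gamma=\Gamma_0$. ∎

**Lemma 2.11.** *Let $F_i$ be large and standard, and let $J=\{j\ne i: d\mid a_j-a_i\}$. Then, for some constants $c'\ne0$ and $c$,*
$$P_{i,d}\equiv c'\exp(cy)\prod_{j\in J}(x-a_j)^{m_j}\pmod{y^{m_i}}.$$
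*If $F_j$ is large for some $j\in J$, then $\nu(i,d)\ge N/(2K)$.*

*Proof.* The logarithms of $P_{i,d}$ and of the product have the same coefficients of $y^r$ for $2\le r<m_i$. This gives the congruence. If $\nu(i,d)<N/(2K)$ and $j\in J$, then **(1.5)** gives $m_j\le\deg P_{i,d}\le\nu(i,d)$, so $F_j$ is small. ∎

**Lemma 2.12.** *Every large component $F_l$ which is not extreme is standard.*

*Proof.* Let $F_e$ be the extreme component for which $d=|a_l-a_e|$ is greater, and let $F_{e'}$ be the other one. If $a_l=a_*$, choose the labels so that $m_e\ge m_{e'}$, and put $m'=m_{e'}$. Otherwise put $m'=0$.

We have $d\ge D/2$. So the only large components which can lie in $Z(e,d)$ are $F_e$, $F_l$ and, when $a_l=a_*$, $F_{e'}$.

We claim that $F_e$ and $F_l$ are $d$-linked. Suppose not. As in the proof of **(2.4)**, there is a class of degree $\le R+S$ on $Z(e,d)$ which restricts to a non-zero polynomial $g$ on $F_e$, and which vanishes on every other fixed component of $Z(e,d)$ except possibly $F_{e'}$. Multiply it by $(x-a_{e'})^{m'}$ and apply **(1.2)**. We get
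$$g\,(x-a_{e'})^{m'}\equiv h\,P_{e,d}\pmod{y^{m_e}}.$$
Here $h\ne0$, and by **(2.11)**
$$\deg h\le R+S+m'-\nu(e,d)\le R+S+m_e-N/(2K).$$
Substitute the congruence of **(2.11)** and cancel the unit $(x-a_{e'})^{m'}$. Then **(1.5)** gives $\deg g\ge m_l>R+S$. This contradiction proves the claim.

By **(2.9)** and **(2.10)**, $F_e$ has a negligible number of active weights. By **(2.2)**, a residue class modulo $d$ contains at most $5+2S$ weights of $F_l$. So **(2.8)**(1) applies. The measure it provides is $\Gamma_0$, by **(2.8)**(3) applied to $F_e$.

Hence every active weight of $F_l$ is thick or of the form $\pm(a_l-a_j)$, and their number is negligible. By **(2.8)**(2) and (3), $\Gamma_0$ represents $F_l$. ∎

This completes the proof of **(2.1)**.

## §3. Proofs of the three theorems

We keep the assumptions of **(2.0)**, and again allow $D=0$. Orient $M$ so that $\int_Mx^n=1$, and put
$$\hat A_0=\Bigl(\frac{x/2}{\sinh(x/2)}\Bigr)^N.$$

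**Lemma 3.1.** *The classes $\hat A(M)$ and $\hat A_0$ agree in degrees $\le N-S-2K$.*

*Proof.* Let $r$ be even, with $2\le r\le N-S-2K$. Put
$$\Theta_r=Q_r-2\sum_jm_j(x-a_j)^r.$$
On a large component $F_i$ we have
$$Q_r\equiv\sum_w\sum_t\binom rt w^{r-t}s_t(i,w)\,y^t\pmod{y^{m_i}}.$$
By **(2.1)**, the coefficient of $y^t$ in $\Theta_r$ is therefore zero for $2\le t<m_i$.

So the second derivative $\Theta_r''$ has at least $\sum_{F_i\text{ large}}(m_i-2)\ge N-S-2K$ zeros, counted with multiplicity. Its degree is at most $r-2$, so it vanishes. The coefficient of $x^r$ now gives $s_r(TM\otimes\mathbf C)=2Nx^r$. These power sums determine $\hat A(M)$ in the stated range. ∎

**Lemma 3.2.** *For any fixed component $F_l$, let $\Sigma_l$ be the sum of its positive weights, with multiplicity. Then*
$$\Sigma_l\ge\frac N{2K}\,|a_l-a_*|.$$

*Proof.* We may assume that $a_l\ne a_*$. Let $F_e$ be the extreme component for which $d=|a_l-a_e|$ is greatest. Then $d=|a_l-a_*|+D/2$, so it suffices to show that $\nu(l,d)\ge N/(2K)$.

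If $F_l$ is large, this follows from **(2.1)** and **(2.11)**.

Let $F_l$ be small. Since $d>D/2$ and the $a_j$ are distinct, $F_e$ is the only large component in $Z(e,d)$. By **(2.2)**, its roots of weight $d$ have slopes $\pm1$. Their multiplicities are determined by $s_2(e,d)$ and $s_3(e,d)$. Since $F_e$ is standard, one of $\pm(x-a_l)$ occurs among them. Hence $F_l\subset Z(e,d)$, again by **(2.2)**. Therefore $\nu(l,d)\ge m_e-m_l\ge N/(2K)$. ∎

**Lemma 3.3.** *If $t\in N/2+\mathbf Z$ and $|t|<N/(4K)$, then $\int_M\hat A(M)\exp(tx)=0$.*

*Proof.* By Wu's formula, $w_2(M)\equiv Nx\pmod2$. So $M$ has a $\mathrm{Spin}^c$ structure with determinant $L^{2t}$, and a double cover of the circle acts on it. The equivariant index of its Dirac operator is a Laurent polynomial $I(z)$ in $z^{1/2}$. The integral in question is $I(1)$.

By the Lefschetz formula of Atiyah–Segal–Singer [ASe], [ASi],
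$$z^{-ta_*}I(z)=\sum_l\pm z^{t(a_l-a_*)}\int_{F_l}\frac{\hat A(F_l)\exp(ty)}{\prod\bigl(z^{w/2}\exp(\kappa y/2)-z^{-w/2}\exp(-\kappa y/2)\bigr)},$$
where the product is over the roots of $F_l$ of positive weight.

Let $z>0$. As $z\to\infty$, the $l$-th term is $O(z^{-\epsilon_l})$, where
$$\epsilon_l=\Sigma_l/2-|t|\,|a_l-a_*|.$$
As $z\to0$, it is $O(z^{\epsilon_l})$. We have $\epsilon_l>0$ by **(3.2)** and the inequality $\Sigma_l>0$.

A finite sum of real powers of $z$ which tends to zero at both ends vanishes identically. So $I=0$. ∎

*Proof of Theorem C.* Consider the polynomial
$$\Delta(t)=\int_M\bigl(\hat A(M)-\hat A_0\bigr)\exp(tx).$$
By **(3.1)**, its degree is less than $S+2K$. By Riemann–Roch on $\mathbf{CP}^n$,
$$\int_M\hat A_0\exp(tx)=\binom{t+N/2-1}{n},$$
which vanishes for $t\in N/2+\mathbf Z$ with $|t|<N/2$. So by **(3.3)**, $\Delta$ has at least $N/(2K)-1>S+2K$ zeros.

Hence $\Delta=0$, and $\hat A(M)=\hat A_0$. The $\hat A$-class determines the rational Pontryagin classes, and $H^*(M,\mathbf Z)$ is torsion free. Thus $p(M)=(1+x^2)^{n+1}$. ∎

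From now on $C$ is the constant of Theorem C, which we take to be an integer.

*Proof of Theorem A.* We may assume $k\ge2$. Put $K_s=k^{(C+2)^s}$. Among the $k+1$ disjoint intervals
$$[N/K_{s+1},\,N/K_s),\qquad0\le s\le k,$$
one contains no $m_i$. Let $K=K_s$ for such an $s$. Then
$$K^C\Bigl(1+\sum_{m_i<N/K}m_i\Bigr)\le K^C+\frac{kN}{K^2}\le K^C+\frac N2.$$
So Theorem C applies when $n\ge n_0(k):=2K_k^{\,C}$. This number satisfies $\log\log n_0(k)=O(k)$. ∎

*Proof of Theorem B.* Take $\delta=1/(2C)$. A non-trivial action has at least two fixed components, so the hypothesis forces $N^\delta\ge2$.

Put $K=\lceil N^\delta\rceil$. Then $2\le K\le N^{2\delta}$, and hence $K^C\le N$. No fixed component has $m_i<N/K$, so Theorem C applies. ∎

## References

[AB] M. F. Atiyah and R. Bott, The moment map and equivariant cohomology. Topology 23 (1984), 1–28.

[AH] M. F. Atiyah and F. Hirzebruch, Spin-manifolds and group actions. Essays on Topology and Related Topics, Springer, 1970, 18–28.

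[ASe] M. F. Atiyah and G. B. Segal, The index of elliptic operators II. Ann. of Math. 87 (1968), 531–545.

[ASi] M. F. Atiyah and I. M. Singer, The index of elliptic operators III. Ann. of Math. 87 (1968), 546–604.

[BT] R. Bott and C. Taubes, On the rigidity theorems of Witten. J. Amer. Math. Soc. 2 (1989), 137–186.

[Br] G. E. Bredon, Introduction to compact transformation groups. Academic Press, 1972.

[Dj] I. J. Dejter, Smooth $S^1$-manifolds in the homotopy type of $\mathbf{CP}^3$. Michigan Math. J. 23 (1976), 83–95.

[De] A. Dessai, Homotopy complex projective spaces with $\mathrm{Pin}(2)$-action. Topology Appl. 122 (2002), 487–499.

[DW] A. Dessai and B. Wilking, Torus actions on homotopy complex projective spaces. Math. Z. 247 (2004), 505–511.

[Ed] A. L. Edmonds, Orientability of fixed point sets. Proc. Amer. Math. Soc. 82 (1981), 120–124.

[EGH] D. Eisenbud, M. Green and J. Harris, Cayley–Bacharach theorems and conjectures. Bull. Amer. Math. Soc. 33 (1996), 295–324.

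[Ha] A. Hattori, $\mathrm{Spin}^c$-structures and $S^1$-actions. Invent. Math. 48 (1978), 7–31.

[HY] A. Hattori and T. Yoshida, Lifting compact group actions in fiber bundles. Japan. J. Math. 2 (1976), 13–25.

[Ho] G. Hoheisel, Primzahlprobleme in der Analysis. Sitzungsber. Preuss. Akad. Wiss. (1930), 580–588.

[Ja] D. M. James, Smooth $S^1$-actions on homotopy $\mathbf{CP}^4$'s. Michigan Math. J. 32 (1985), 259–266.

[Ma] M. Masuda, On smooth $S^1$-actions on cohomology complex projective spaces. The case where the fixed point set consists of four connected components. J. Fac. Sci. Univ. Tokyo 28 (1981), 127–167.

[MS] J. W. Milnor and J. D. Stasheff, Characteristic classes. Ann. of Math. Studies 76, Princeton University Press, 1974.

[Pe1] T. Petrie, Smooth $S^1$ actions on homotopy complex projective spaces and related topics. Bull. Amer. Math. Soc. 78 (1972), 105–153.

[Pe2] T. Petrie, Torus actions on homotopy complex projective spaces. Invent. Math. 20 (1973), 139–146.

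[TW] E. Tsukada and R. Washiyama, $S^1$-actions on cohomology complex projective spaces with three components of the fixed point sets. Hiroshima Math. J. 9 (1979), 41–46.

[Wa] K. Wang, Differentiable circle group actions on homotopy complex projective spaces. Math. Ann. 214 (1975), 73–80.

[Yo] T. Yoshida, On smooth semifree $S^1$ actions on cohomology complex projective spaces. Publ. RIMS, Kyoto Univ. 11 (1976), 483–496.
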